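\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,times,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}{{\bf Proof:} }{\hspace*{\fill}$\Box$\vspace{2mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\LARGE\bf Cartograms and Separated Nets with Optimal Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A separated net is a set of points that are not too close to each other and leave no large holes. In 1998 Burago and Kleiner, and independently McMullen, found separated nets in the plane that are not bi-Lipschitz equivalent to $\Z^2$. It remained open how much distortion is needed to match a net with the lattice within distance $R$ of the origin. In the worst case this quantity was known to be unbounded and to be at most a power of $R$. Here we show that it is $(\log R)^{3/4}$, up to a power of $\log\log R$.

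We obtain this from a result on cartograms. Every $n\times n$ table of weights from a fixed positive range can be realized by a homeomorphism of distortion $(\log n)^{3/4+o(1)}$ that gives each cell an area equal to its weight. The construction uses a balance condition that resembles the one-sidedness of area-universal layouts. An explicit table shows that the exponent $3/4$ cannot be lowered.
\end{abstract}

\section{Introduction}

A cartogram redraws a map so that its regions have prescribed areas and keep their neighbors. This can rarely be done without damaging the shapes, and one wants to keep the damage small. In this paper we measure it by the \emph{distortion} of the redrawing, which is the least $L\geq1$ such that both the map and its inverse are $L$-Lipschitz.

The basic instance is a \emph{table}, which assigns a weight from a fixed range $[1,\Gamma]$ to each unit cell of $[0,n]^2$. A \emph{cartogram} of the table is a homeomorphism from $[0,n]^2$ onto a subset of the plane under which the area of every cell becomes its weight.

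The same problem arises in metric geometry. A set $X\subseteq\R^2$ is a \emph{separated net} if the distances between its points are bounded below by a positive constant and every point of the plane is within bounded distance of $X$. Assume that $0\in X$, and let $B(R)$ be the disk of radius $R$ about the origin. We define $D_X(R)$ as the least $L$ for which there is a bijection $f:X\to\Z^2$ with $f(0)=0$ such that $f$ is $L$-Lipschitz on $X\cap B(R)$ and $f^{-1}$ is $L$-Lipschitz on $\Z^2\cap B(R)$. We study how fast $D_X(R)$ can grow.

\subsection{Related Work}

Eppstein \emph{et al.}~\cite{EMSV} proved that a layout of rectangles realizes all assignments of areas with unchanged contacts exactly when it is \emph{one-sided}, that is, when each maximal segment is a full side of some rectangle. Alam \emph{et al.}~\cite{ABFKKU} used this to obtain rectilinear cartograms with the optimal number of corners. They first build a skeleton whose segments are one-sided, and only then move the segments to obtain the areas. Evans \emph{et al.}~\cite{Table} realized every table with convex quadrilaterals. These results concern the number of corners and not the distortion.

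Gromov~\cite{Gromov} asked whether every separated net is bi-Lipschitz equivalent to the lattice. Burago and Kleiner~\cite{BK} and McMullen~\cite{McM} showed that it need not be, by constructing bounded densities that are not Jacobians of bi-Lipschitz maps. Thus $D_X(R)$ can be unbounded. Dymond \emph{et al.}~\cite{DKK} extended the obstruction to maps that are only Lipschitz. On the positive side, Rivi\`ere and Ye~\cite{RY} realized bounded densities by H\"older homeomorphisms, and McMullen~\cite{McM} gave H\"older bijections between nets. This bounds $D_X(R)$ by a power of $R$. Burago and Kleiner~\cite{BK2} gave a sufficient condition for bounded distortion.

Dymond and Kalu\v{z}a~\cite{DK} began the study of the range between Lipschitz and H\"older, with the aim of finding the sharp threshold. They excluded the modulus of continuity $t(\log\frac1t)^{\alpha_0}$ for some $\alpha_0>0$, and suggested that the threshold lies at the H\"older end of the range. They also proposed to compare nets by the growth of the Lipschitz constants of $f$ and $f^{-1}$ on $B(R)$. For this growth they expected a lower bound of $(\log R)^{\alpha_0}$, and noted that their methods do not appear to give one.

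\subsection{Our Results}

We determine the worst-case growth in the plane up to a power of $\log\log R$. Every separated net satisfies the first of the following bounds, and some separated net satisfies the second:
\[
D_X(R)=O\big((\log R)^{3/4}(\log\log R)^{7}\big),\qquad
D_X(R)=\Omega\big((\log R)^{3/4}(\log\log R)^{-5/2}\big).
\]
The same bounds, with $n$ in place of $R$, hold for cartograms of tables. The lower bound proves the statement expected in~\cite{DK}, for every exponent below $3/4$. In the upper bound the bijection depends on $R$, as the definition of $D_X(R)$ allows.

Our plan resembles that of Alam \emph{et al.}~\cite{ABFKKU}: prepare a skeleton along which walls can slide without harm, and then slide them to obtain the areas. A two-sided segment is harmful because the walls on its two sides slide past each other. In a grid every inner line is two-sided. We therefore bend the lines until the weights on the two sides of each line are \emph{balanced}, so that the walls on both sides move nearly in step.

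Several ideas are borrowed. Adjusting areas by moving points along parallel lines goes back to Knothe~\cite{Knothe}. From Nash~\cite{Nash} we take the observation that a perturbation perpendicular to a derivative changes its length only to second order. The bends are chosen with a theorem of Banaszczyk~\cite{Ban}. The lower bound looks at a segment of nearly maximal stretch, as in~\cite{BK,McM}; the pattern that we place next to this segment, and its analysis, are new.

\section{Preliminaries}
\label{sec:prelim}

A \emph{density} is a measurable function with values between two positive constants. A bi-Lipschitz map $\Phi$ with positive Jacobian carries a density $\rho$ to the density $\Phi_\#\rho=(\rho/\det D\Phi)\circ\Phi^{-1}$. We identify $\R^2$ with $\mathbb{C}$ when convenient. We use Kirszbraun's theorem, by which an $L$-Lipschitz map from a subset of the plane to the plane has an $L$-Lipschitz extension to the whole plane.

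\subsection{Balancing Vectors}

Banaszczyk~\cite{Ban} proved the following. If $C\subseteq\R^d$ is a convex body of standard Gaussian measure at least $1/2$, and $v_1,\dots,v_T$ have length at most $1$, then $\sum\pm v_t\in5C$ for some choice of signs. We need a continuous version.

\begin{lemma}
\label{lem:ban}
Let $V_1,\dots,V_T$ be $a$-Lipschitz functions of mean zero from $[-\pi,\pi]$ to a real Hilbert space. Let $e_1,\dots,e_N$, $N\geq2$, be vectors of length at most $1$. Then there are $\xi_1,\dots,\xi_T$ such that $|\langle\sum_tV_t(\xi_t),e_k\rangle|=O(a\sqrt{\log N})$ for all $k$.
\end{lemma}
\begin{proof}
Keep an interval for each $t$, initially $[-\pi,\pi]$, and halve all intervals repeatedly. Passing from an interval of length $l$ to one of its halves changes the mean of $V_t$ by $\pm v_t$, where $\|v_t\|\leq al$ and the sign depends on the half. In the span of the $v_t$, the conditions $|\langle x,e_k\rangle|\leq\sqrt{2\ln 8N}$ cut out of a large ball a convex body of Gaussian measure at least $1/2$. So we can choose the halves such that each inner product changes by $O(al\sqrt{\log N})$. These changes form a geometric series, and the intervals shrink to points $\xi_t$.
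\end{proof}

\subsection{Slicing Layouts}

Halve a square $Q$ repeatedly, by vertical and horizontal cuts in turn. This gives generations of rectangles of aspect ratio $1$ or $2$. The next lemma is the construction of Rivi\`ere and Ye~\cite{RY}; see also~\cite{BK2,Dymond}.

\begin{lemma}
\label{lem:RY}
Let $g$ be a density on $Q$ with mean $\bar g$. Suppose that the means of $g$ on the two halves of any rectangle of generation $k$ differ by at most $\epsilon_k$, where $\sum\epsilon_k\leq1$. Then there is a homeomorphism $\Psi$ of $Q$ that fixes the boundary pointwise and has Jacobian $g/\bar g$ almost everywhere. Its distortion is bounded in terms of the bounds on $g$.
\end{lemma}
\begin{proof}
By \cite[Lemma 1]{RY}, each rectangle of generation $k$ has a $(1+O(\epsilon_k))$-Lipschitz homeomorphism onto itself that fixes its boundary pointwise and whose Jacobian on each half is constant and proportional to the mean of $g$ on that half. These maps combine to a homeomorphism $\Psi_k$ of $Q$. The compositions $\Psi_0\circ\dots\circ\Psi_k$ have bounded Lipschitz constants and Jacobians bounded below, hence bounded distortion. They converge uniformly, and the limit gives every rectangle $E$ of every generation the area $\int_Eg/\bar g$.
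\end{proof}

\section{Cartograms with Small Distortion}
\label{sec:upper}

Let $\rho:\R^2\to[1/\Gamma,\Gamma]$ be $\Gamma$-Lipschitz and equal to $1$ outside $[-n,n]^2$. We construct a map with Jacobian $\rho$ on this square in three phases. A map $\Phi$ bends the plane so that certain nearly vertical lines become balanced. A map $G$ then stretches the plane horizontally by a factor $K$, compresses it vertically by the same factor, and slides the horizontal lines, which are our walls, until the areas are nearly correct. Finally Lemma~\ref{lem:RY} removes the remaining error.

In this section constants depend only on $\Gamma$, and $n$ is large. We put
\[
H=\lceil\log_2n\rceil,\quad m=10\lceil\log_2H\rceil,\quad M=2^m,\quad
\theta=(Hm^5)^{-1/2},\quad K=m^3\theta^{-3/2},\quad \ell=K^2/\theta .
\]
Then $K\leq H^{3/4}m^7$ and $\ell/\theta\leq\sqrt M$. The scales are $r_j=2^{H+m-j}$. With $T=H+2m$ we have $r_0\geq nM$ and $r_T=1/M$. The \emph{windows} of scale $r_j$ are the squares $w$ of a grid of side $M^3r_j$. They come with a smooth periodic partition of unity $\chi_w$, where $\chi_w$ is supported in the concentric square of twice the size and has $a$-th derivatives $O((M^3r_j)^{-a})$.

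We start from $\Phi_0(x,y)=(x,y)$ and $G_0(x,y)=(Kx,y/K)$. A negative index stands for the index $0$. The first two phases are interleaved, and the maps are built in the order
\[
\Phi_1,\ \dots,\ \Phi_{m+1},\ G_1,\ \Phi_{m+2},\ G_2,\ \dots,\ \Phi_{T+m},\ G_T .
\]
Lemmas~\ref{lem:gentle}--\ref{lem:slide} are proved together by induction along this order.

\subsection{Gentle Steps}

The \emph{frame} $(p,q)$ of $\Phi_j=(\Phi_j^1,\Phi_j^2)$ is $(\nabla\Phi_j^1,\nabla\Phi_j^2)$. The frame of $G_j$ is $(K^{-1}\partial_xG_j,\,K\partial_yG_j)$. In both cases we regard $p$ and $q$ as complex numbers and write $q/p=\lambda+\ii\nu$. The Jacobian is then $\nu|p|^2$, and we call $\lambda$ the \emph{slant}. Both sequences begin with the frame $(1,\ii)$.

Step $j$ of either sequence, leading from $(p,q)$ to $(p',q')$, is \emph{gentle} if $p'-p$ and $q'-q$ are $(M/r_j)$-Lipschitz and
\[
p'=p(1+\alpha),\qquad q'=q+p(\lambda\alpha+\ii\beta+\varepsilon),
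\]
where $\beta$ is real and
\begin{equation}
\label{eq:gentle}
\beta=O(1),\qquad\alpha=O(\theta),\qquad\re\alpha=O(\theta^2m),\qquad
\varepsilon=O(\theta m),\qquad\im\varepsilon=O(\theta^2m^2).
\end{equation}
The constants in (\ref{eq:gentle}) are fixed from left to right. When we verify one of these estimates, its own constant and the later ones occur only in terms of smaller order. Hence the constants do not grow during the induction.

We call $(j',z')$ \emph{close} to $(j,z)$ if $|j-j'|\leq3m$ and $|z-z'|\leq M^5r_j$.

\begin{lemma}
\label{lem:gentle}
Suppose that the steps made so far in one sequence were gentle and were applied to maps with Jacobian $O(1)$. Then $1/2\leq|p|\leq2$ and $|\lambda|\leq1/\theta$, and each step changed the Jacobian by $\beta|p|^2+O(\theta^2m^2)$. Between close pairs of an index and a point, $\arg p$ differs by $O(\theta m)$, $\log|p|$ by $O(\theta^2m^2)$, and $\lambda$ by $O(\theta m^2)$.
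\end{lemma}
\begin{proof}
A step adds $\alpha+O(\theta^2)$ to $\log p$. So it changes $\arg p$ by $O(\theta)$ and $\log|p|$ by $O(\theta^2m)$. Moreover,
\[
\frac{q'}{p'}=\lambda+\frac{\ii(\nu+\beta)+\varepsilon}{1+\alpha},\qquad
\frac1{1+\alpha}=1-\ii\im\alpha+O(\theta^2m).
\]
Thus $\lambda$ changes by $O(\theta m)$ and $\nu$ by $\beta+O(\theta^2m^2)$. There are $O(H)$ steps and $H\theta^2=m^{-5}$, which gives the first claims.

At index $j$ the functions $\log p$ and $\lambda$ and the Jacobian are $(M^2/r_j)$-Lipschitz. To compare close pairs, go back to index $j-10m$ at both points. There the values differ by at most $M^{-3}$, and we have undone only $O(m)$ steps.
\end{proof}

\subsection{Bending the Lines}

We now define $\Phi_j$. Let $r=r_j$, and let $w$ be a window of this scale with center $z_w$. Let $\lambda_w$ be the slant of $\Phi_{j-1}$ at $z_w$. Define $s_w$ by letting $-K^2s_w$ be the slant of $G_{j-m-1}$ at $\Phi_{j-1}(z_w)$. Then $|s_w\lambda_w|\leq\theta^{-2}K^{-2}\leq\theta$. The direction of bending is the vector field
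\[
\tau=(\tau_1,\tau_2)=\sum_w\chi_w\,\frac{(1,\lambda_w)}{1-s_w\lambda_w}.
\]

For each window $w$, tile the plane by a grid of $r/\theta^2\times r/\theta$ rectangles whose long sides are parallel to $p(z_w)$. The tiles that meet $w$ are the \emph{blocks} of $w$. For each block $b$ take an affine copy $\chi_b$ of a fixed smooth bump, such that $\chi_b=1$ on $b$ and $\chi_b$ is supported in the concentric double $2b$. Take the two indices of a window modulo $2$ and those of a tile modulo $3$. This divides the blocks into $36$ \emph{classes}, and the sets $2b$ within a class are disjoint. Given a \emph{phase} $\xi_b\in[-\pi,\pi]$ for each block, we set
\[
\varphi=r\sin\Big(\sum_b\xi_b\chi_b\Big),\qquad\Phi_j=\Phi_{j-1}+\varphi\tau .
\]

\begin{lemma}
\label{lem:bend}
For all phases this step is gentle with $\beta=0$. The map $\Phi_j$ is a diffeomorphism of the plane with distortion $O(1/\theta)$. Its Jacobian lies in $[1/2,2]$ and differs by $O(\theta^2m^3)$ between close pairs.
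\end{lemma}
\begin{proof}
We have $\nabla\varphi=O(\theta)$ and $D^2\varphi=O(\theta^2/r)$. At a point of $2b$, the vector $p$ makes an angle $O(\theta m)$ with the long side of $b$. Hence the derivative of $\varphi$ along $p$ is $O(\theta^2m)$. Also $\varphi\nabla\tau=O(\theta^{-1}M^{-3})$. So $\alpha=\nabla(\varphi\tau_1)/p$ satisfies (\ref{eq:gentle}). Since $\tau_2-\lambda\tau_1=O(\theta m^2)$, we get
\[
p\varepsilon=\nabla(\varphi\tau_2)-\lambda\nabla(\varphi\tau_1)=O(\theta^2m^2).
\]
The second derivatives of $\varphi\tau$ are $O(1/r)$, so the step is gentle. Each step changes the Jacobian by $O(\theta^2m^2)$, and both claims on the Jacobian follow as in Lemma~\ref{lem:gentle}. Finally, $\Phi_j$ is a local diffeomorphism at bounded distance from $\Phi_0$, hence a diffeomorphism, and $D\Phi_j=O(1/\theta)$.
\end{proof}

\subsection{Balancing the Two Sides}

Let $\mu_j$ be the distribution of $r_j\sin U$, where $U$ is uniform in $[-\pi,\pi]$. Let $\kappa_j=\mu_{j+1}*\mu_{j+2}*\cdots$. Then $\kappa_j$ is supported in $[-r_j,r_j]$ and $\kappa_{j-1}=\mu_j*\kappa_j$. The Fourier transform of each factor is a Bessel function that decays like $|\omega|^{-1/2}$, so $\kappa_j$ is a smooth function. By scaling, its $a$-th derivative is $O(r_j^{-a-1})$. For $1\leq k\leq T$ we define the bent density at scale $r_k$ as
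\[
\rho_k=\big((\Phi_{k+m})_\#\rho\big)*(\kappa_k\otimes\kappa_k).
\]
Its values lie in $[1/(2\Gamma),2\Gamma]$. Call a number $s$ \emph{legal} for $k$ at a point $\zeta$ if it is an integer multiple of $\theta/K^2$ and $|K^2s+\lambda|\leq\theta m^3/2$, where $\lambda$ is the slant of $G_{k-1}$ at $\zeta$.

The next lemma plays a role similar to one-sidedness. Its integral compares the weights on the two sides of a segment.

\begin{lemma}
\label{lem:balance}
The phases can be chosen such that for all $k$ and $\zeta$, all $s$ legal for $k$ at $\zeta$, and all $0\leq Y\leq\ell r_k$,
\[
\int_0^Y\partial_x\rho_k\big(\zeta-t(s,1)\big)\,dt=O(m^5\theta^{-2}).
\]
\end{lemma}
\begin{proof}
A \emph{test} consists of an index $k$, a multiple $s$ of $\theta/K^2$, an interval $I$ and a real number $c$. Let $\kappa_{k,j}=\kappa_k*\kappa_j$. The value of the test at index $j$ is
\[
A_j=\int\rho\;\kappa_{k,j}'\big(\Phi_j^1-s\Phi_j^2-c\big)\,\mathbf 1_I(\Phi_j^2)\,dz .
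\]
Consider step $j$, and write $r=r_j$, $R=\max(r_j,r_k)$ and $u=\Phi_{j-1}^1-s\Phi_{j-1}^2$. The kernel $\kappa_{k,j}$ is supported in $[-2R,2R]$, and its $a$-th derivative is $O(R^{-a-1})$. We approximate $A_j$ by
\[
\tilde A_j=\int\rho\;\kappa_{k,j}'(u+\varphi-c)\,\mathbf 1_I(\Phi_{j-1}^2)\,dz .
\]
Suppose for a moment that the phases are independent and uniform. At each point some $\chi_b$ equals $1$, so $\varphi$ has distribution $\mu_j$ there. Hence the expectation of $\tilde A_j$ is $A_{j-1}$.

\emph{Choosing the phases.}
We fix the phases one class at a time. The sets $2b$ in a class are disjoint. Fixing a class therefore changes the conditional expectation of $\tilde A_j$ by a sum $\sum_bV_b(\xi_b)$, where each $V_b$ has mean zero and depends on the test. We treat the blocks of each window $w$ separately. For $w$ we consider the tests in which $|k-j|\leq m$, $K^2|s-s_w|\leq\theta m^3$, and $I$ is a dyadic interval of length between $r$ and $M^2r$. We regard $V_b(\xi_b)$ as a family of functions of $c$, with the Hilbert norm
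\[
\|V\|^2=\sum_{k,s,I}\int\big(V^2+R^2(\partial_cV)^2\big)\,\frac{dc}R .
\]

Let $a(c)$ be the area of $\{z\in2b:|u(z)-c|\leq3R\}$. Since $|sq|=O(\theta)$, the derivative of $u$ along the long side of $b$ is at least $1/4$ on $2b$. Hence $a(c)=O(Rr/\theta)$. Also $\int a(c)\,dc/R$ is six times the area of $2b$, which is $O(r^2/\theta^3)$. Fix $k$, $s$ and the length of $I$. Differentiating under the integral gives
\[
\sum_I\big(|\partial_\xi V_b|+R\,|\partial_c\partial_\xi V_b|\big)=O\big(rR^{-3}a(c)\big).
\]
So these tests contribute $O(r^2R^{-6}\cdot Rr\theta^{-1}\cdot r^2\theta^{-3})=O(\theta^{-4})$ to $\|\partial_\xi V_b\|^2$. There are $O(m)$ values of $k$, $O(m^3)$ values of $s$ and $O(m)$ lengths. Thus $V_b$ is $O(m^{5/2}\theta^{-2})$-Lipschitz.

Every function in such a family satisfies $|V(c)|\leq\|V\|$ and $|V(c)-V(c')|\leq\|V\|\sqrt{|c-c'|/R}$. A window has $M^{O(1)}$ blocks. They affect $M^{O(1)}$ triples $(k,s,I)$, each on a range of $c$ of length $M^{O(1)}R$. It therefore suffices to control $M^{O(1)}$ point evaluations. By Lemma~\ref{lem:ban} there are phases for which the blocks of $w$ in the current class change each test considered for $w$ by $O(m^3\theta^{-2})$. We choose these phases.

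\emph{The effect of one step.}
Let $s$ be legal for $k$ at $\zeta$. Take any interval $I$ with $|I|\leq\ell r_k$ and any $c$ such that the segment $\{(c+sy,y):y\in I\}$ lies within distance $O(\ell r_k)$ of $\zeta$. Let $j\geq1$ and $|j-k|\leq m$. The integrands of $A_j$ and $\tilde A_j$ are supported in a set of diameter $O(M^2r)$, so only $O(1)$ windows $w$ are involved. For each of them $(j-m-1,\Phi_{j-1}(z_w))$ is close to $(k-1,\zeta)$. By Lemma~\ref{lem:gentle} we have $K^2|s-s_w|\leq\theta m^3$.

Split $I$ into $O(m)$ dyadic intervals of the lengths considered above and at most two pieces shorter than $r$. The short pieces contribute $O(1)$. Summing over the intervals, windows and classes gives $\tilde A_j-A_{j-1}=O(m^4\theta^{-2})$.

The integrals $A_j$ and $\tilde A_j$ differ in two ways. First, $\Phi_j^2-\Phi_{j-1}^2=O(r/\theta)$. Where the kernel is nonzero, the two indicator functions therefore differ on an area $O(Rr/\theta)$, which costs $O(1/\theta)$. Second, the argument of the kernel in $A_j$ is $u+\varphi(\tau_1-s\tau_2)-c$, and
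\[
\tau_1-s\tau_2-1=\sum_w\chi_w\frac{(s_w-s)\lambda_w}{1-s_w\lambda_w}=O(m^3/K^2).
\]
This costs $O(R^{-3}\cdot rm^3K^{-2}\cdot R\ell r_k)=O(m^3/\theta)$. Altogether $A_j-A_{j-1}=O(m^4\theta^{-2})$.

\emph{Summing the steps.}
If $k>m$, then $A_{k-m}=O(|I|/r_{k-m})=O(1)$. Otherwise we start from $A_0$. The constant density contributes nothing to $A_0$, and $\rho=1$ outside $[-n,n]^2$, so $A_0=O(n^2/r_0^2)=O(1)$. After at most $2m$ steps we obtain $A_{k+m}=O(m^5\theta^{-2})$.

Replacing $\kappa_{k,k+m}$ by $\kappa_k$ changes this value by $O(\ell/M)$. Up to sign, the result is the integral along our segment of the $x$-derivative of $(\Phi_{k+m})_\#\rho$, smoothed horizontally by $\kappa_k$. The vertical smoothing in $\rho_k$ averages this integral over vertical translates of the segment by at most $r_k$, and each translate obeys the same bound.
\end{proof}

\subsection{Sliding the Walls}

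Put $\rho_0=1$ and $d_k=\rho_k-\rho_k*(\mu_k\otimes\mu_k)$. Then
\begin{equation}
\label{eq:d}
\rho_k-\rho_{k-1}=d_k+O(\theta^2m^3).
\end{equation}
For $k\geq2$ this holds because $\kappa_{k-1}=\mu_k*\kappa_k$ and $\Phi_{k+m}-\Phi_{k+m-1}=O(r_k/(\theta M))$. For $k=1$ it holds because $\det D\Phi_{m+1}=1+O(\theta^2m^3)$ and $r_0\geq nM$.

We now define $G_k$. Let $w$ be a window of scale $r_k$, and let $p_w$ and $\lambda_w$ now refer to the frame of $G_{k-1}$ at its center. Let $s$ be a multiple of $\theta/K^2$ nearest to $-\lambda_w/K^2$. By Lemma~\ref{lem:gentle}, $s$ is legal for $k$ within distance $M^4r_k$ of the center. With $Y_0=\ell r_k$, the amount of sliding is
\[
a_w(\zeta)=\int_0^{Y_0}(1-t/Y_0)\,d_k\big(\zeta-t(s,1)\big)\,dt .
\]
We claim that on the support of $\chi_w$,
\begin{equation}
\label{eq:a}
|\partial_xa_w|\leq\theta K^2,\qquad(\partial_y+s\partial_x)a_w=d_k+O(\theta^2).
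\end{equation}
Indeed, let $Y\leq Y_0$ and $P(\zeta)=\int_0^Y\rho_k(\zeta-t(s,1))\,dt$. Lemma~\ref{lem:balance} gives $\partial_xP=O(\theta K^2/m)$, and $(\partial_y+s\partial_x)P=O(1)$. So $\nabla P=O(\theta K^2/m)$. The corresponding integral of $d_k$ is $P-P*(\mu_k\otimes\mu_k)$. It is therefore $O(r_k\theta K^2/m)$, and its $x$-derivative is $O(\theta K^2/m)$. Now $a_w$ is the average of these integrals over $Y\in[0,Y_0]$, while $d_k-(\partial_y+s\partial_x)a_w$ is the integral for $Y=Y_0$ divided by $Y_0$. This proves (\ref{eq:a}).

Small errors in the Jacobian will be collected in a slowly varying factor $f_k$. Put $f_k=1$ and $E_k=0$ for $k\leq0$. Let $f_w$ be the value of $f_{k-1}$ at the center of $w$, and let $n_w=\ii/\overline{p_w}$, a vector perpendicular to $p_w$. With $\eta=1/(28\Gamma m)$ we set
\[
G_k=G_{k-1}+\frac1K\sum_w\chi_wf_wa_wn_w,\qquad
f_k=f_{k-1}+\eta E_{k-7m},\qquad E_k=\det DG_k-f_k\rho_k .
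\]

\begin{lemma}
\label{lem:slide}
This step is gentle, and $G_k$ is a diffeomorphism of the plane with distortion $O(K)$. We have $E_k=O(\theta^2m^4)$ and $1/2\leq f_k\leq2$. Moreover $\Lip(E_k)\leq M^2/r_k$ and $\Lip(f_k)\leq M^{-5}/r_k$.
\end{lemma}
\begin{proof}
The derivatives of $a_w$ of order $i\leq2$ are $O(\ell r_k^{1-i})$. This gives the Lipschitz condition for a gentle step, and it shows that the terms of $p'-p$ and $q'-q$ containing $\nabla\chi_w$ are $O(M^{-2})$. On the support of $\chi_w$ we have $f_w=f_{k-1}+O(M^{-2})$ and $K^2s=-\lambda+O(\theta m^2)$. By (\ref{eq:a}),
\begin{align*}
p'-p&=\sum_w\chi_wf_wK^{-2}(\partial_xa_w)\,n_w+O(M^{-2}),\\
q'-q-\lambda(p'-p)&=f_{k-1}d_k\sum_w\chi_wn_w+O(\theta^2m^2).
\end{align*}
Here $n_w/p=\ii|p|^{-2}\,\overline p/\overline{p_w}$. By Lemma~\ref{lem:gentle}, the quotient $\overline p/\overline{p_w}$ has real part $1+O(\theta^2m^2)$ and imaginary part $O(\theta m)$. Hence (\ref{eq:gentle}) holds with $\beta=f_{k-1}d_k/|p|^2$.

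By Lemma~\ref{lem:gentle} and (\ref{eq:d}), the Jacobian increases by $f_{k-1}(\rho_k-\rho_{k-1})+e_k$, where $|e_k|\leq\delta$ for a fixed $\delta=O(\theta^2m^3)$. Thus
\[
E_k=E_{k-1}+e_k-\eta\rho_kE_{k-7m}.
\]
Let $S=8\Gamma\delta/\eta=O(\theta^2m^4)$, and suppose that $|E_i|\leq S$ for $i<k$. The recurrence gives $|E_{k-1}-E_{k-7m}|\leq7m(\delta+2\Gamma\eta S)=7m\delta+S/2$. Therefore
\[
|E_k|\leq(1-\eta\rho_k)S+\delta+\eta\rho_k(7m\delta+S/2)\leq S-\eta\rho_kS/2+2\delta\leq S .
\]
It follows that $|f_k-1|\leq T\eta S=O(m^{-2})$. Next, $\Lip(f_k)\leq\eta\sum_{i\leq k-7m}M^2/r_i\leq M^{-5}/r_k$. The Jacobian is $O(M/(\theta r_k))$-Lipschitz and $\rho_k$ is $O(1/r_k)$-Lipschitz, which gives the bound on $\Lip(E_k)$.

The Jacobian $f_k\rho_k+E_k$ lies between two positive constants, $DG_k=O(K)$, and $G_k-G_0$ is bounded. So $G_k$ is a diffeomorphism with distortion $O(K)$.
\end{proof}

\subsection{Removing the Remaining Error}

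\begin{lemma}
\label{lem:upper}
There is a homeomorphism of the plane with distortion $O((\log n)^{3/4}(\log\log n)^7)$ whose Jacobian equals $\rho$ almost everywhere on $[-n,n]^2$.
\end{lemma}
\begin{proof}
Let $\Phi=\Phi_{T+m}$, $G=G_T$ and $F_0=G\circ\Phi$. In terms of the two frames,
\[
DF_0=K\,p_G\otimes p_\Phi+K^{-1}q_G\otimes q_\Phi=O(K+K^{-1}\theta^{-2})=O(K).
\]
The Jacobian of $F_0$ lies between two positive constants, so $F_0$ has distortion $O(K)$. Let $g=(F_0)_\#\rho$, and let $Q$ be a square of side $O(Kn)$ containing $F_0([-n,n]^2)$. We compare $g$ with
\[
g_k=(G_k)_\#\rho_k=(1/f_k)\circ G_k^{-1}+O(\theta^2m^4).
\]
By the bound on $\Lip(f_k)$, the density $g_k$ varies by $O(\theta^2m^4)$ on sets of diameter $O(M^3r_k)$.

Consider a rectangle of the slicing of $Q$ with shorter side $t$. If $t\geq M^3r_T$, choose $k\in[1,T]$ with $M^3r_k\leq t<2M^3r_k$. For all $z$ and all $v\in[-r_k,r_k]^2$ we have
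\[
|G_k(\Phi_{k+m}(z)+v)-F_0(z)|=O(\ell r_k)\leq t/M^2 .
\]
So $g$ arises from $g_k$ by moving mass a distance at most $t/M^2$. Both densities are bounded, hence their means on either half of the rectangle differ by $O(M^{-2})$.

If $t<M^3r_T$, we use $g_T$. By Lemma~\ref{lem:bend}, and because $\rho$ is Lipschitz, $\Phi_\#\rho$ varies by $O(\theta^2m^3)$ over distances $O(r_T)$. Hence $\Phi_\#\rho-\rho_T=O(\theta^2m^3)$, and so $g-g_T=O(\theta^2m^3)$ everywhere.

In both cases the means of $g$ on the two halves differ by $O(\theta^2m^4)$. Since $g$ is $M^{O(1)}$-Lipschitz, the differences decay geometrically after $O(H)$ generations. Their sum over all generations is $O(H\theta^2m^4)=O(1/m)$. Take $\Psi$ from Lemma~\ref{lem:RY} and extend it by the identity. Then $\sqrt{\bar g}\;\Psi\circ F_0$ is the required map.
\end{proof}

\section{Necessity of the Exponent 3/4}
\label{sec:lower}

We now construct a density that forces nearly the same distortion. The parameters of this section are unrelated to those of the previous one. Let $\varepsilon>0$ be a small absolute constant and let $L$ be a sufficiently large integer. Constants in $O(\cdot)$ depend on neither. We put
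\[
\gamma=(L\ln L)^{-4/3},\quad W=\varepsilon/\gamma,\quad h=\varepsilon/\sqrt\gamma,\quad
N=\lfloor W/\ln^2L\rfloor,\quad M=L^{100},\quad T=\lceil4\gamma^{-1}\ln L\rceil .
\]
Each of $W$, $Nh$ and $T$ is at most $L^2$.

\subsection{The Density}

The \emph{pattern} is a function on the strip $\R\times[0,Nh]$. The strip consists of $N$ rows of height $h$, and in row $a$ the pattern is
\[
\tfrac12+\tfrac14\cos(\omega_ax),\qquad\text{where }\omega_a=1+a/N .
\]
The rows have different frequencies, so no way of shifting them makes them cancel.

Let $t_k=M^{4(T-k)}$. For every \emph{level} $k\in\{0,\dots,T-1\}$ and every direction $\pi i/L^2$ with $0\leq i<L^2$, take a family of parallel strips of width $Nht_k$ and period $Mt_k$. Each strip carries a rotated copy of the pattern, scaled by $t_k$. At a point that lies in some strip, $\rho_L$ is given by a strip of the largest level containing it, with ties broken by direction. Elsewhere $\rho_L=1/2$. Finally let $R_L=M^{4T+3}$, so that
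\begin{equation}
\label{eq:RL}
\ln R_L=O\big(L^{4/3}(\ln L)^{10/3}\big).
\end{equation}

\subsection{The Obstruction}

For the application to nets we must also exclude approximate solutions.

\begin{lemma}
\label{lem:lower}
Let $\Omega$ be a disk of radius $R_L$. There is no $L$-Lipschitz map $F:\Omega\to\R^2$ such that
\begin{equation}
\label{eq:weak}
\Big|\int\psi\,(\det DF-\rho_L)\Big|\leq Mt^2\Lip(\psi)
\end{equation}
for all Lipschitz functions $\psi$ supported in a disk of radius $t\geq M$ inside $\Omega$.
\end{lemma}
\begin{proof}
Suppose that $F$ exists.

\emph{Choosing a level.}
For $0\leq k\leq T$ let $s_k=M^2t_k$, and let $\Omega_k$ be the closed disk concentric with $\Omega$ of radius $R_L/2+10\sum_{i<k}s_i$. Let $\sigma_k$ be the maximum of $|F(z)-F(z')|/|z-z'|$ over pairs in $\Omega_k$ at distance at least $s_k$. Then $\sigma_0\leq\dots\leq\sigma_T\leq L$. Restrict $F$ to a maximal $s_k$-separated subset of $\Omega_k$ and extend it by Kirszbraun's theorem. This gives a $\sigma_k$-Lipschitz map $F_k$ with $|F-F_k|\leq2Ls_k$ on $\Omega_k$. For $\psi$ supported in $\Omega_k$, integration by parts gives
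\begin{equation}
\label{eq:stable}
\int\psi\,(\det DF-\det DF_k)=O\Big(L^2s_k\int|\nabla\psi|\Big).
\end{equation}
Apply (\ref{eq:weak}) and (\ref{eq:stable}) to the distance from the complement of $\Omega_0$. Since $\det DF_0\leq\sigma_0^2$ and $\rho_L\geq1/4$, we get $\sigma_0\geq1/3$. As $(1+\gamma)^T>3L$, there is a level $k$ with $\sigma_{k+1}\leq(1+\gamma)\sigma_k$.

Rescale the domain and the image so that $t_k=1$, and write $F_{k+1}=\sigma\cdot(u,v)$ with $\sigma=\sigma_{k+1}$. The map $(u,v)$ is $1$-Lipschitz, so
\begin{equation}
\label{eq:uv}
u_y^2\leq2(1-u_x),\qquad v_x^2\leq2(1-u_x).
\end{equation}
Let $J=u_xv_y-u_yv_x$. For $\psi$ supported in a disk of radius $t\geq1$ inside $\Omega_{k+1}$, the estimates (\ref{eq:weak}) and (\ref{eq:stable}) become
\begin{equation}
\label{eq:weak2}
\Big|\int\psi\,(\sigma^2J-\rho_L)\Big|\leq t^2\Lip(\psi)/M .
\end{equation}

\emph{Choosing a box.}
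By subdividing an extremal segment we find a pair $z,z'$ that attains $\sigma_k$ and has distance $\Lambda\in[M^2,2M^2]$. Some strip of level $k$ has a piece $S$ of length $\Lambda$ whose two ends are within $O(M+\Lambda/L^2)=O(\gamma\Lambda)$ of $z$ and $z'$. We use the coordinates of this strip, and name the pair so that $z$ is on the left. Rotate the image so that $F(z')-F(z)$ points along the positive first axis. Then $1-u_x$ is nonnegative and has mean $O(\gamma)$ on every horizontal line of $S$.

Every other family of strips of level at least $k$ covers a fraction $O(Nh/M)$ of $S$. For larger levels this holds because the period is smaller than both sides of $S$. For level $k$ it holds because the family meets each horizontal line with period $O(L^2M)$, which is less than $\Lambda$. There are at most $L^4$ families.

Choose a box $P=[x_1,x_1+4W]\times[0,Nh]$ in $S$ uniformly at random, and let $\delta(y)=\int_{x_1}^{x_1+4W}(1-u_x)\,dx$. By (\ref{eq:uv}) and Markov's inequality, some choice has all of the following properties.
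\begin{itemize}
\item[(a)] The numbers $\delta(0)$, $\delta(Nh)$ and the mean of $\delta$ are $O(\varepsilon)$.
\item[(b)] The means of $|u_y|$ on $P$ and on both vertical sides of $P$ are $O(\sqrt\gamma)$.
\item[(c)] The density $\rho_L$ differs from the pattern on a fraction $O(L^6/M)$ of $P$.
\end{itemize}
Translate the image so that $u(x_1,0)=0$. Then $u=O(N)$ on the left side of $P$ and $u=4W+O(N)$ on the right side.

Let $\bar u(y)$ be the mean of $u-x$ on the line of $P$ at height $y$. On that line $|u-x-\bar u(y)|\leq\delta(y)$. For $y$ in row $a$, let $\Delta(y)=|\bar u(y)-\bar u(y_a)|$, where $y_a$ is the bottom of the row. By (b) the mean of $\Delta$ is $O(h\sqrt\gamma)=O(\varepsilon)$.

\emph{The test function.}
Fix a smooth function $b\geq0$ with support in $[1,3]$ and integral $1$. Put $c_a=e^{\ii\omega_a\bar u(y_a)}$ and
\[
\Theta(\xi)=b(\xi/W)\sum_{a=1}^N\frac{\ii c_a}{\omega_a}e^{-\ii\omega_a\xi},
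\qquad\text{so that}\qquad
\Theta'(\xi)=b(\xi/W)\sum_{a=1}^Nc_ae^{-\ii\omega_a\xi}+O(N/W).
\]
Note that $b(u/W)$ vanishes on the vertical sides of $P$. We estimate the integral of $\Theta'(u)$ first against the pattern and then against $J$.

Fix a line at height $y$ in row $a$. On it the pattern is a combination of the functions $e^{\ii\mu x}$ with $\mu\in\{0,\omega_a,-\omega_a\}$. Up to an error $O(N)$, the integral of $\Theta'(u)$ times the pattern along the line is the corresponding combination of the terms
\[
\int A_{a'}(x)\,e^{\ii(\mu-\omega_{a'})x}\,dx,\qquad
A_{a'}=b(u/W)\,c_{a'}e^{-\ii\omega_{a'}(u-x)},\qquad1\leq a'\leq N .
\]
Each $A_{a'}$ vanishes at both ends and has total variation $O(1+\delta(y))$. By integration by parts, a term with $\mu\neq\omega_{a'}$ is $O((1+\delta(y))/|\mu-\omega_{a'}|)$. These terms add up to $O((1+\delta(y))N\ln N)$. The remaining term has $a'=a$ and coefficient $1/8$. Since $\int b(u/W)u_x\,dx=W$, it contributes
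\[
\tfrac18W\big(1+O(\delta(y)+\Delta(y))\big).
\]
We integrate over $y$ and use $N\ln N=o(W)$, together with (a) and (c). For small $\varepsilon$ and large $L$ we obtain
\begin{equation}
\label{eq:big}
\Big|\int_P\Theta'(u)\,\rho_L\Big|\geq NhW/10 .
\end{equation}

By Stokes' theorem $\int_P\Theta'(u)J=\oint_{\partial P}\Theta(u)\,dv$, and only the horizontal sides contribute. On each of them $\int v_x^2\,dx=O(1)$ by (\ref{eq:uv}) and (a). Writing $1=u_x+(1-u_x)$, we also have
\[
\int|\Theta(u)|^2dx\leq\int_\R|\Theta|^2+O(N^2)=O(NW+N^2\ln N)=O(NW),
\]
because the cross term of $a\neq a'$ in $\int_\R|\Theta|^2$ is $O(1/|\omega_a-\omega_{a'}|)$. The Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:small}
\int_P\Theta'(u)\,J=O(\sqrt{NW}).
\end{equation}

Finally, taper $\Theta'(u)\mathbf 1_P$ linearly to zero in layers of thickness $M^{-1/2}$ along the horizontal sides of $P$. The result is $O(N\sqrt M)$-Lipschitz and is supported in a disk of radius $O(L^2)$. Apply (\ref{eq:weak2}) to its real and imaginary parts. Both the resulting error and the contribution of the layers are $O(L^6/\sqrt M)$. So (\ref{eq:big}) and (\ref{eq:small}) imply $h\sqrt{NW}=O(\sigma^2)=O(L^2)$. But $h\sqrt{NW}\geq hW/(2\ln L)=\frac12\varepsilon^2L^2\ln L$, a contradiction for large $L$.
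\end{proof}

Lemmas~\ref{lem:upper} and~\ref{lem:lower} determine the distortion needed for tables.

\begin{theorem}
\label{th:table}
Fix $\Gamma\geq3$. For cartograms of $n\times n$ tables with weights in $[1,\Gamma]$, distortion $O((\log n)^{3/4}(\log\log n)^7)$ always suffices, and distortion $\Omega((\log n)^{3/4}(\log\log n)^{-5/2})$ is sometimes required.
\end{theorem}
\begin{proof}
Given a table, start from the constant $1$ and add in each cell a smooth bump whose integral is the weight minus $1$. Lemma~\ref{lem:upper}, applied to this density with a larger constant in place of $\Gamma$, gives the cartogram.

Conversely, take the largest $L$ with $2R_L\leq n$, and give each cell four times the integral of $\rho_L$ over it as its weight. These weights lie in $[1,3]$. Suppose that a cartogram has distortion at most $L$. Scale it by $1/2$, and reflect it if necessary. Its Jacobian is then nonnegative and has the same integral as $\rho_L$ on every cell. This implies (\ref{eq:weak}), contrary to Lemma~\ref{lem:lower}. By (\ref{eq:RL}), $L$ has the stated order.
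\end{proof}

\section{Separated Nets}
\label{sec:nets}

We pass between densities and nets in the manner of~\cite{BK,McM}, keeping track of the constants.

\subsection{From Cartograms to Bijections}

\begin{lemma}
\label{lem:netupper}
Every separated net $X$ with $0\in X$ has $D_X(R)=O((\log R)^{3/4}(\log\log R)^7)$. The constant depends only on the separation and the covering radius of $X$.
\end{lemma}
\begin{proof}
Let $b\geq0$ be a smooth bump of integral $1$ that is positive on a disk about $0$ of twice the covering radius. Then $\sum_{x\in X}b(\cdot-x)$ is a Lipschitz density. Let $n=\lceil R^2\rceil$, and change this density outside $B(n/2)$ so that it equals $1$ outside $[-n,n]^2$. Let $F$ be the map of Lemma~\ref{lem:upper}, translated so that $F(0)=0$, and let $L$ be its distortion.

For $x\in X\cap B(n/4)$ and $y\in\Z^2$, give the pair $xy$ the weight $\int b(z-x)\,dz$, taken over the preimage under $F$ of the unit square centered at $y$. The weights at each $x$ add up to $1$. Those at each $y$ add up to at most $1$, with equality for $y\in B(2R)$. The bipartite matching polytope is integral, so the pairs of positive weight contain a matching that covers all of $X\cap B(n/4)$ and of $\Z^2\cap B(2R)$.

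A matched pair satisfies $|F(x)-y|=O(L)$ and $|x-F^{-1}(y)|=O(L)$. Since $X$ and $\Z^2$ are separated, the matching is $O(L)$-Lipschitz in both directions. Extend it arbitrarily to a bijection $f$, and subtract $f(0)$, which is $O(L)$.
\end{proof}

\subsection{A Worst-Case Net}

For every large power of two $L$, let $\Omega_L$ be the disk of radius $R_L$ about $(3R_L,0)$. These disks are disjoint. Let $\rho=\rho_L$ on $\Omega_L$, and $\rho=1/2$ elsewhere. Cut each strip $\R\times[j-\frac12,j+\frac12]$, $j\in\Z$, into rectangles of $\rho$-mass $1$, with one rectangle centered at the origin. The widths lie between $4/3$ and $4$, so the centers form a separated net $X^*$.

\begin{lemma}
\label{lem:netlower}
For every large power of two $L$ we have $D_{X^*}(L^5R_L)>L$.
\end{lemma}
\begin{proof}
Let $R=L^5R_L$, and suppose that a bijection $f$ shows $D_{X^*}(R)\leq L$. Extend the restrictions of $f$ and $f^{-1}$ to $B(R)$ to $L$-Lipschitz maps $F$ and $\hat F$ of the plane. Both fix $0$. On $B(R/2L)$, both $\hat F\circ F$ and $F\circ\hat F$ are within $O(L^2)$ of the identity.

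Let $\Omega'=B(R/2L^2)$. Then $F(\partial\Omega')$ lies in the annulus $L^2R_L/4\leq|y|\leq R/2L$, on which $\hat F$ has no zero. The curve $\hat F(F(\partial\Omega'))$ winds once around $0$, so $F(\partial\Omega')$ has winding number $\pm1$. After a reflection of $\Z^2$ we may assume that it is $1$.

Let $\psi$ be $1$-Lipschitz and supported in a disk of radius $t\geq M$ inside $\Omega_L$. Put $\Xi=\psi\circ\hat F$ on $B(R/2L)$ and $\Xi=0$ elsewhere. The support of $\Xi$ has diameter $O(Lt)$ and lies in the hole of the annulus. Hence $\int_{\Omega'}(\Xi\circ F)\det DF=\int\Xi$ by the degree formula. On $\Omega'$ the difference $\Xi\circ F-\psi$ is $O(L^2)$ and is supported on an area $O(t^2)$. Therefore
\begin{align*}
\int\psi\det DF&=\int\Xi+O(L^4t^2)=\sum_{y\in\Z^2}\Xi(y)+O(L^4t^2)\\
&=\sum_{x\in X^*}\psi(x)+O(L^4t^2)=\int\psi\rho_L+O(L^4t^2).
\end{align*}
So $F$ satisfies (\ref{eq:weak}) on $\Omega_L$, contrary to Lemma~\ref{lem:lower}.
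\end{proof}

The function $D_{X^*}$ is nondecreasing. Lemmas~\ref{lem:netupper} and~\ref{lem:netlower}, together with (\ref{eq:RL}), now give our main theorem.

\begin{theorem}
\label{th:main}
Every separated net $X$ in the plane with $0\in X$ satisfies
\[
D_X(R)=O\big((\log R)^{3/4}(\log\log R)^7\big),
\]
and the net $X^*$ satisfies $D_{X^*}(R)=\Omega\big((\log R)^{3/4}(\log\log R)^{-5/2}\big)$ for all large $R$.
\end{theorem}

\section{Conclusion and Open Problems}

We showed that the worst-case distortion between a planar net and the lattice within radius $R$ is $(\log R)^{3/4+o(1)}$, and that the same holds for cartograms of tables. The exponent has the same origin in both bounds. If the stretch may grow by a factor $1+\theta^2$ per scale, then an imbalance of about $\theta^{-2}$ can be achieved and cannot be avoided. Absorbing this imbalance takes stretch $\theta^{-3/2}$, and there is room for about $\theta^{-2}$ scales. The correct power of $\log\log R$ remains open.

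Dymond and Kalu\v{z}a~\cite{DK} observed that if a net is regular in their sense for the modulus $t(\log\frac1t)^\alpha$, then the Lipschitz constants on $B(R)$ are $O((\log R)^\alpha)$. Hence $X^*$ is irregular for every $\alpha<3/4$. We do not prove the converse statement that every planar net is regular for $\alpha>3/4$. It would require a single bijection for all $R$, with a stretch $K$ that increases gradually from scale to scale.

Our cartograms have a free outline, and at large scales they are long and thin. Can the same distortion be achieved when the outline must remain a square? It would also be interesting to find the exponent in three and more dimensions.

\begin{thebibliography}{99}

\bibitem{ABFKKU}
M.~J. Alam, T.~Biedl, S.~Felsner, M.~Kaufmann, S.~G. Kobourov, and T.~Ueckerdt.
Computing cartograms with optimal complexity.
\emph{Discrete Comput. Geom.}, 50(3):784--810, 2013.

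\bibitem{Ban}
W.~Banaszczyk.
Balancing vectors and Gaussian measures of $n$-dimensional convex bodies.
\emph{Random Structures Algorithms}, 12(4):351--360, 1998.

\bibitem{BK}
D.~Burago and B.~Kleiner.
Separated nets in Euclidean space and Jacobians of biLipschitz maps.
\emph{Geom. Funct. Anal.}, 8(2):273--282, 1998.

\bibitem{BK2}
D.~Burago and B.~Kleiner.
Rectifying separated nets.
\emph{Geom. Funct. Anal.}, 12(1):80--92, 2002.

\bibitem{Dymond}
M.~Dymond.
Lipschitz constant $\log n$ almost surely suffices for mapping $n$ grid points onto a cube.
arXiv:2010.15073.

\bibitem{DK}
M.~Dymond and V.~Kalu\v{z}a.
Highly irregular separated nets.
\emph{Israel J. Math.}, 253, 2023. arXiv:1903.05923.

\bibitem{DKK}
M.~Dymond, V.~Kalu\v{z}a, and E.~Kopeck\'a.
Mapping $n$ grid points onto a square forces an arbitrarily large Lipschitz constant.
\emph{Geom. Funct. Anal.}, 28, 2018. arXiv:1704.01940.

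\bibitem{EMSV}
D.~Eppstein, E.~Mumford, B.~Speckmann, and K.~Verbeek.
Area-universal and constrained rectangular layouts.
\emph{SIAM J. Comput.}, 41(3):537--564, 2012.

\bibitem{Table}
W.~Evans, S.~Felsner, M.~Kaufmann, S.~G. Kobourov, D.~Mondal, R.~I. Nishat, and K.~Verbeek.
Table cartogram.
\emph{Comput. Geom.}, 68:174--185, 2018.

\bibitem{Gromov}
M.~Gromov.
Asymptotic invariants of infinite groups.
In \emph{Geometric Group Theory, Vol.~2}. Cambridge University Press, 1993.

\bibitem{Knothe}
H.~Knothe.
Contributions to the theory of convex bodies.
\emph{Michigan Math. J.}, 4:39--52, 1957.

\bibitem{McM}
C.~T. McMullen.
Lipschitz maps and nets in Euclidean space.
\emph{Geom. Funct. Anal.}, 8(2):304--314, 1998.

\bibitem{Nash}
J.~Nash.
$C^1$ isometric imbeddings.
\emph{Ann. of Math.}, 60(3):383--396, 1954.

\bibitem{RY}
T.~Rivi\`ere and D.~Ye.
Resolutions of the prescribed volume form equation.
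\emph{NoDEA Nonlinear Differential Equations Appl.}, 3(3):323--369, 1996.

\end{thebibliography}

\end{document}
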